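# Plane continua, diffeomorphisms, and the universal orbit equivalence relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homeomorphism of one-dimensional locally connected continua in the plane is Borel bireducible with the universal orbit equivalence relation of Polish group actions. So is topological conjugacy of $C^\infty$ diffeomorphisms of any compact manifold of dimension at least two. Both results rest on a construction of a free group acting on a sequence of trees. The same construction shows that every Polish group is a quotient of a closed subgroup of the unitary group of $\ell^2$, answering a question of Kechris.

## 1. Introduction

An *orbit equivalence relation* is one induced by a Borel action of a Polish group on a standard Borel space. We call an equivalence relation *complete* if it is Borel reducible to some orbit equivalence relation and every orbit equivalence relation is Borel reducible to it.

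### Continua

Zielinski [Z] proved that homeomorphism of compact metric spaces is complete. Chang and Gao [CG1] proved the same for continua, Cieśla [Ci] for locally connected continua, and Krupski and Vejnar [KV] for absolute retracts. All these proofs use infinite-dimensional spaces.

In each positive finite dimension the exact complexity has remained unknown (see [KV]). Following [CG2], let $\mathsf H_n$ and $\mathsf C_n$ denote homeomorphism of compact subsets and of subcontinua of $[0,1]^n$. Let $\mathsf R_n$ denote equivalence of compact subsets under homeomorphisms of $[0,1]^n$. Chang and Gao [CG2] showed that for $n\ge2$ these relations are strictly above isomorphism of countable graphs. Dudák and Vejnar [DV] showed that locally connected plane continua are not classifiable by countable structures.

**Theorem A.** *Homeomorphism of one-dimensional locally connected continua in the plane is complete. The relations $\mathsf C_n$, $\mathsf H_n$ and $\mathsf R_n$ are complete for every $n\ge2$.*

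Neither the dimension of the spaces nor the ambient dimension can be lowered. Zero-dimensional compacta and compact subsets of the line are classifiable by countable structures (see [CG2]), and complete relations are not [H].

### Diffeomorphisms

Smale proposed classifying the diffeomorphisms of a compact manifold up to conjugacy by homeomorphisms. Foreman and Gorodetski [FG] proved that this relation has no complete numerical invariants in dimension at least two and is not Borel in dimension at least five. Peng [Pg] proved that it is not classifiable by countable structures in dimension at least two. We determine its exact complexity.

**Theorem B.** *Let $M$ be a compact smooth manifold of dimension at least two. Topological conjugacy of $C^\infty$ diffeomorphisms of $M$ is complete. So is conjugacy of homeomorphisms of $M$.*

In dimension one these relations are classifiable by countable structures [H, Pg].

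### Polish groups

Kechris asked whether every Polish group is a topological quotient of a closed subgroup of the unitary group $U(\ell^2)$ with the strong operator topology (see [GP, Pe]). Gao and Pestov [GP] proved this for abelian groups. Ding [D] constructed a Polish group having every Polish group as a quotient. Ding, Li and Peng [DLP] used it to show that a non-universal Polish group can induce a complete relation.

Let $\mathcal H$ be the group of increasing homeomorphisms $g$ of $[0,\infty)$ such that $g(x)-x\to0$ as $x\to\infty$. Give it the right-invariant metric $\|g-h\|=\sup_x|g(x)-h(x)|$. Its elements are uniformly continuous, so it is a topological group. It is a convex $G_\delta$ subset of $\mathrm{id}+C_0[0,\infty)$, so it is Polish.

**Theorem C.** *Each of the groups $U(\ell^2)$ and $\mathcal H$ has a closed subgroup of which every Polish group is a topological quotient. Consequently each of them induces a complete orbit equivalence relation.*

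The second sentence follows from the first by the Mackey–Hjorth extension theorem [G, Theorem 3.5.2].

### Method

In Section 2 we construct actions of a free group on trees that control homomorphisms into all Polish groups. This proves Theorem C for $U(\ell^2)$. In Section 3 we turn these actions into actions on intervals, which proves Theorem C for $\mathcal H$. The group $\mathcal H$ acts on a spiral in the plane, and in Section 4 we use this to code its closed subsets by plane compacta. Sections 5 and 6 deduce Theorems A and B.

Obtaining all Polish groups from a completed free group is also the approach of [D], which uses Graev-type metrics instead of trees. Matching accumulating isolated pieces by a back-and-forth argument is an idea from [Z, CG1]. The passages from trees to Hilbert spaces, and from invariant orders to actions on the line, are classical. Standard descriptive set theory is used as in [K, G].

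## 2. A free group acting on trees

**Lemma 2.1.** *Let $G,L$ be Polish groups, $F$ a group, and $\alpha:F\to G$, $\rho:F\to L$ homomorphisms with $\alpha(F)$ dense. Suppose that*

1. *$\rho(w_n)\to1$ implies $\alpha(w_n)\to1$;*
2. *$\alpha(\rho^{-1}(W))$ is somewhere dense for every neighbourhood $W$ of $1$ in $L$.*

*Then there is a continuous open homomorphism from $H=\overline{\rho(F)}$ onto $G$.*

*Proof.* By (1), $\rho(w)\mapsto\alpha(w)$ is a well-defined continuous homomorphism. Since $G$ is complete in its two-sided uniformity, it extends to a continuous homomorphism $p:H\to G$.

By (2) and translation, every nonempty open subset of $H$ has somewhere dense image. Hence preimages of closed nowhere dense sets are nowhere dense, and $p(H)$ is nonmeagre by the Baire category theorem. Being an analytic subgroup, $p(H)$ is open by Pettis's theorem, and hence closed. It is also dense, so $p(H)=G$. A continuous surjective homomorphism of Polish groups is open. ∎

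Let $S_1,S_2,\dots$ be disjoint countably infinite sets. From now on $F$ is the free group with basis $S=\bigcup_m S_m$.

**Proposition 2.2.** *There are actions of $F$ on countable trees $T_k$ $(k\ge1)$, with base vertices $o_k$, such that the following hold. Write*
$$\ell_k(w)=d_{T_k}(o_k,wo_k),\qquad \psi(w)=\sum_{k\ge1}4^{-k}\ell_k(w).$$

- **(T1)** *For $s\in S_m$ we have $\ell_m(s)=1$, and $\ell_k(s)=0$ for $k\ne m$.*
- **(T2)** *For each vertex $v$ of each $T_k$ and all sufficiently large $m$, every element of $S_m$ fixes $v$.*
- **(T3)** *Let $G$ be a Polish group with a compatible left-invariant metric $d\le1/4$. There is a homomorphism $\alpha:F\to G$ with dense image such that each $\alpha(S_m)$ is somewhere dense and $d(1,\alpha(w))\le\psi(w)$ for all $w\in F$.*

The proof uses median graphs, which are the 1-skeleta of CAT(0) cube complexes [Ch]. A connected graph is *median* if, for any three vertices, exactly one vertex lies on a geodesic between each two of them. A subgraph is *convex* if it contains all geodesics between its vertices. A *square* is a 4-cycle. A *hyperplane* is a class of the equivalence relation on edges generated by being opposite in a square. We need the following standard facts; see [BC, V, Ch, Sa].

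- **(M1)** Nonempty convex subgraphs of median graphs are median, as is the Cartesian product of a median graph with an edge. Gluing two median graphs along isomorphic nonempty convex subgraphs gives a median graph in which both are convex.
- **(M2)** In a median graph, the convex hull of a finite set is finite.
- **(M3)** Deleting the edges of a hyperplane from a median graph leaves two components, and each deleted edge joins them. A geodesic contains at most one edge of each hyperplane.

In a gluing as in (M1), every square lies in one of the two graphs. Otherwise it would have two opposite vertices in the common part, and convexity would put the whole square there. Also, the union of an increasing sequence of median graphs, each convex in the next, is median and contains each term as a convex subgraph.

*Proof of Proposition 2.2.* Put $F_0=\{1\}$ and $F_k=\langle S_1,\dots,S_k\rangle$. Enumerate $F$ as $w_1=1,w_2,\dots$.

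**The graphs.** We construct median graphs $X_k$ with vertex set $F_k$ and edges coloured by $1,\dots,k$. The coloured graph $X_k$ will be invariant under left translation by $F_k$, and will satisfy:

$(*)$ in every square, opposite edges have the same colour and adjacent edges have different colours.

Let $X_0$ be a point. Given $X_{k-1}$, let $C_k$ be the convex hull in $X_{k-1}$ of $\{w_1,\dots,w_k\}\cap F_{k-1}$. It is finite and contains $1$. To form $X_k$, put the translate $wX_{k-1}$ on each coset $wF_{k-1}\subseteq F_k$, and add the following edges with colour $k$:
$$\{wc,\;wsc\}\qquad(w\in F_k,\ s\in S_k,\ c\in C_k).\tag{1}$$

For fixed $(w,s)$, these edges join $wC_k\subseteq wX_{k-1}$ to $wsC_k\subseteq wsX_{k-1}$. Together with those two subgraphs they form a prism, the product of $C_k$ with an edge.

Consider the graph with vertex set $F_k/F_{k-1}$ and one edge from $wF_{k-1}$ to $wsF_{k-1}$ for each $(w,s)\in F_k\times S_k$. It is a tree, since it is obtained from the Cayley tree of $F_k$ by contracting the edges whose labels are not in $S_k$. So $X_k$ is built from $X_{k-1}$ by attaching prisms and copies of $X_{k-1}$ one at a time, each along a convex subgraph. Therefore $X_k$ is median and $X_{k-1}$ is convex in it. Each square lies in a prism or in a copy of $X_{k-1}$, so $(*)$ holds.

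The union $X=\bigcup_kX_k$ is a left-invariant median graph on $F$ satisfying $(*)$. Its edges of colour $k$ are given by (1) with $w$ ranging over $F$. Each element of $F$ lies in $C_m$ for all large $m$.

**The trees.** By $(*)$, each hyperplane has a single colour. Let the vertices of $T_k$ be the components left when all edges of colour $k$ are deleted from $X$. By $(*)$, all edges of a given hyperplane of colour $k$ join the same two components, and these are distinct by (M3). Give $T_k$ one edge for each such hyperplane. Then $T_k$ is connected, and each edge separates it by (M3). So it is a tree, and $F$ acts on it. Let $o_k$ be the component of $1$.

A geodesic in $X$ from $1$ to $w$ projects to a path in $T_k$ without repeated edges. It therefore has exactly $\ell_k(w)$ edges of colour $k$.

For $s\in S_m$, the pair $\{1,s\}$ is an edge of colour $m$, which gives (T1). If $m>k$ and $c\in C_m$, then $\{c,sc\}$ is an edge of colour $m$ for every $s\in S_m$. Hence $s$ fixes the vertex of $T_k$ containing $c$, which gives (T2).

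**The homomorphisms.** Suppose $\alpha$ has been defined on $F_{k-1}$. Since $C_k$ is finite,
$$V_k=\{g\in G: d(\alpha(c),g\alpha(c))\le4^{-k}\text{ for all }c\in C_k\}$$
is a neighbourhood of $1$. Let $\alpha$ map $S_k$ onto a countable dense subset of $V_k$. Since $V_1=G$, the resulting homomorphism has dense image.

By left invariance, $\alpha$ maps the endpoints of each edge of colour $k$ to points at distance at most $4^{-k}$. Summing along a geodesic from $1$ to $w$ gives (T3). ∎

Lemma 2.1 and (T3) immediately give the following.

**Corollary 2.3.** *Let $L$ be a Polish group and $\rho:F\to L$ a homomorphism such that*

- **(a)** *$\rho(w_n)\to1$ implies $\psi(w_n)\to0$, for every sequence $(w_n)$ in $F$;*
- **(b)** *every neighbourhood of $1$ contains $\rho(S_m)$ for some $m$.*

*Then every Polish group is a topological quotient of $\overline{\rho(F)}$.*

*Proof of Theorem C for $U(\ell^2)$.* Let $b(w)$ be the function on the edges of $\bigsqcup_kT_k$ that equals $2^{-k}$ on the segment from $o_k$ to $wo_k$ and vanishes elsewhere. Then $\|b(u)-b(w)\|_2^2=\psi(u^{-1}w)$. Gaussian kernels on Hilbert space are positive definite, so $e^{-\psi}$ is a positive definite function on $F$. The GNS construction gives a unitary representation $\rho$ on a separable Hilbert space, with a cyclic unit vector $\eta$ satisfying
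$$\langle\rho(w)\eta,\eta\rangle=e^{-\psi(w)}.$$
This gives (a).

For $c\in F$ and $s\in S_m$ we have
$$\langle\rho(s)\rho(c)\eta,\rho(c)\eta\rangle=\exp\Big(-\sum_k4^{-k}d_{T_k}(co_k,sco_k)\Big).$$
By (T1), each distance in this sum is at most $2|c|+1$, where $|c|$ is the word length. By (T2), the $k$-th distance vanishes for all $s\in S_m$ once $m$ is large. So the inner product tends to $1$ as $m\to\infty$, uniformly in $s\in S_m$. The vectors $\rho(c)\eta$ span a dense subspace, so (b) holds. ∎

## 3. From trees to intervals

Fix $k$ for the next two lemmas. An *ordered tree* is a tree with a linear order $<_v$ on the set $E_v$ of edges at each vertex $v$. Its automorphisms are required to preserve these orders.

**Lemma 3.1.** *The group $F$ acts on a countable ordered tree $T$, with a base vertex $o$, so that (T2) holds for $T$ and*
$$d_T(o,so)\in\{0,2\}\quad(s\in S),\qquad d_T(o,wo)\ge2\ell_k(w)\quad(w\in F).$$

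*Proof.* Let $T'$ be the barycentric subdivision of $T_k$. It also satisfies (T2). Working outward from a root $o$, construct a countable ordered tree $T$ and a graph homomorphism $p:T\to T'$ with $p(o)=o_k$ and the following properties. Each $E_v$ is ordered like $\mathbb Q$, and each edge at $p(v)$ has a dense set of preimages in $E_v$.

Let $\gamma$ be an automorphism of $T'$. Suppose $\varphi$ is an order-preserving isomorphism between finite nonempty subtrees of $T$ with $p\varphi=\gamma p$. By density, $\varphi$ can be extended, keeping these properties, so as to add any adjacent vertex to its domain or to its range. By back-and-forth it extends to an automorphism of $T$ covering $\gamma$.

Choose finite subtrees $\{o\}=Y_1\subseteq Y_2\subseteq\cdots$ exhausting $T$. We lift each generator as follows.

- If $s\in S_m$ and $m\ne k$, then $s$ fixes $o_k$. Take the largest $j\le m$ such that $s$ fixes $p(Y_j)$ pointwise, and choose a lift fixing $Y_j$ pointwise.
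- If $s\in S_k$, choose a vertex over $so_k$ at distance $2$ from $o$, and a lift taking $o$ to that vertex.

Since $F$ is free, these lifts define an action. It satisfies (T2) because $T'$ does. The last inequality holds because $p$ is equivariant and does not increase distances. ∎

**Lemma 3.2.** *For each $\beta\in\{+,-\}^{\mathbb Z}$ there is an action $\lambda_{k,\beta}$ of $F$ on $\mathbb R$ by increasing homeomorphisms, such that:*

1. *$|\lambda_{k,\beta}(s)x-x|\le7$ for all $s\in S$ and $x\in\mathbb R$.*
2. *Each rational number is fixed by all of $\lambda_{k,\beta}(S_m)$ for all large $m$.*
3. *Let $w\in F$ and let $t$ be an integer with $1\le t\le\ell_k(w)$. Then there are $\beta$, equal to $+$ outside $[0,2t+1]$, and $x\in[0,2t+2]$ such that $|\lambda_{k,\beta}(w)x-x|\ge t$.*

*Proof.* Let $T$ be given by Lemma 3.1, let $E$ be its edge set, and let $\tau(v)\in\{0,1\}$ be the parity of $d_T(o,v)$. The action preserves $\tau$. All congruences below are modulo $2$.

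**Local orders.** For each vertex $v$, order $E_v\times\mathbb Z$ as follows. Divide it into blocks $E_v\times\{n,n+1\}$ with $n\equiv\tau(v)$, and order the blocks by $n$. Within the block starting at $n$, make $(e,n+1)$ the immediate successor of $(e,n)$. Order these pairs according to $<_v$ if $\beta_n=+$, and according to its reverse if $\beta_n=-$.

In any linear order under consideration, write $J(e,n)$ for the open interval between $(e,n)$ and $(e,n+1)$. Every linear order extending the local order at $v$ has the following nesting property.

**(N)** If $e\ne f$ are edges at $v$ and $n\equiv\tau(v)$, then $J(f,n)$ and both its endpoints lie in some $J(e,n')$ with $n'\not\equiv\tau(v)$.

Indeed, $n'=n+1$ if $e$ precedes $f$ in the block starting at $n$, and $n'=n-1$ otherwise.

**The global order.** We claim that exactly one linear order $\prec$ on $E\times\mathbb Z$ extends all the local orders.

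For a finite subtree $Y$, put $E_Y=\bigcup_{v\in Y}E_v$. Suppose $E_Y\times\mathbb Z$ has been ordered so as to extend the local orders at the vertices of $Y$. Let an edge $e$ join $v\in Y$ to $u\notin Y$. The ordered sets $E_Y\times\mathbb Z$ and $E_u\times\mathbb Z$ intersect in $\{e\}\times\mathbb Z$.

For $f\in E_Y\setminus\{e\}$, apply (N) successively along the path from $f$ to $e$. This shows that each $(f,j)$ lies in some $J(e,n)$ with $n\not\equiv\tau(v)$. In the local order at $u$, each $(f,j)$ with $f\ne e$ lies in some $J(e,n)$ with $n\not\equiv\tau(u)$, that is, with $n\equiv\tau(v)$.

The two sets thus occupy different gaps of $\{e\}\times\mathbb Z$, so their orders have exactly one common linear extension. Adding vertices one at a time proves the claim. By (N), each $\{e\}\times\mathbb Z$ is unbounded in both directions. By uniqueness, $\prec$ is invariant under the action $w(e,n)=(we,n)$.

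**The action on $\mathbb R$.** Fix an edge $e_0$ at $o$. Order $(E\times\mathbb Z)\times\mathbb Q$ lexicographically, and let $F$ act on the first factor. Identify this countable dense order with $\mathbb Q$ in such a way that $((e_0,n),0)$ corresponds to $n$ for every integer $n$. The action extends to an action $\lambda_{k,\beta}$ on $\mathbb R$ by increasing homeomorphisms. Property (2) follows from (T2) for $T$.

If $e$ and $f$ share a vertex, then $(e,n)\prec(f,n+2)$. For $s\in S$, we can pass from $e_0$ to $se_0$ in at most three steps, each between edges sharing a vertex. Hence
$$(e_0,n-6)\prec(se_0,n)\prec(e_0,n+6).$$
So $s$ moves each integer by at most $6$, and (1) follows by monotonicity.

**Proof of (3).** Let $e_0,e_1,\dots,e_r=w^{-1}e_0$ be the consecutive edges of the smallest segment containing $e_0$ and $w^{-1}e_0$. It contains $o$ and $w^{-1}o$, so $r+1\ge2t$ and therefore $r\ge t$. Let $v_i$ be the common vertex of $e_{i-1}$ and $e_i$, and let $v_{r+1}$ be the other endpoint of $e_r$. Put
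$$a=\tau(v_1),\qquad b=a+2t+1.$$

For $1\le i\le t$, both $a+i-1$ and $b-i$ are congruent to $\tau(v_i)$, so each starts a block at $v_i$. These $2t$ integers are distinct and lie in $[0,2t+1]$. Choose $\beta_{a+i-1}$ so that $e_i$ precedes $e_{i-1}$ in the first of these two blocks. Choose $\beta_{b-i}$ so that $e_{i-1}$ precedes $e_i$ in the second. Let all other signs be $+$. Then
$$(e_i,a+i)\prec(e_{i-1},a+i-1),\qquad (e_{i-1},b-i+1)\prec(e_i,b-i).$$
Combining these inequalities gives
$$(e_t,a+t)\prec(e_0,a)\prec(e_0,b)\prec(e_t,a+t+1).$$

So $(e_0,a)$ and $(e_0,b)$ lie in $J(e_t,a+t)$, where $a+t\equiv\tau(v_{t+1})$. Applying (N) at $v_{t+1},\dots,v_r$ shows that they lie in a single interval $J(e_r,n)$. Since $we_r=e_0$, the map $\lambda_{k,\beta}(w)$ sends both $a$ and $b$ into $(n,n+1)$. As $b-a=2t+1$, it moves one of them by at least $t$. ∎

*Proof of Theorem C for $\mathcal H$.* Fix an increasing 1-Lipschitz homeomorphism $\chi:\mathbb R\to(0,1)$, and put $\chi_k(x)=\chi(2^{-k}x)$. Conjugating $\lambda_{k,\beta}$ by $\chi_k$ gives an action on $[0,1]$ in which each generator moves points by at most $7\cdot2^{-k}$.

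For each $k$, take the finitely many $\beta$ equal to $+$ outside $[0,2^{k+1}+1]$. List the resulting actions in order of increasing $k$, and place them on the intervals $[0,1],[1,2],\dots$. This defines a homomorphism $\rho:F\to\mathcal H$. We verify the hypotheses of Corollary 2.3.

For (b), let $\varepsilon>0$. On all but finitely many of the unit intervals, every generator moves points by less than $\varepsilon$. By Lemma 3.2(2), each remaining interval has a finite partition of mesh less than $\varepsilon$ whose points are fixed by $\rho(S_m)$ for all large $m$. So $\|\rho(s)-\mathrm{id}\|\le\varepsilon$ for all $s\in S_m$ when $m$ is large.

For (a), let $0<\varepsilon\le1$ and put
$$\delta=\inf\{|\chi(x)-\chi(x')|:x\in[0,3],\ |x-x'|\ge\varepsilon\}>0.$$
If $2^{-k}\ell_k(w)\ge\varepsilon$ for some $k$, then Lemma 3.2(3) with $t=\min(\ell_k(w),2^k)$ gives $\|\rho(w)-\mathrm{id}\|\ge\delta$. Hence $\|\rho(w)-\mathrm{id}\|<\delta$ implies $\psi(w)\le\sum_k2^{-k}\varepsilon=\varepsilon$. ∎

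For $\mathbf h=(h_l)\in\mathcal H^{\mathbb N}$, let $[\mathbf h]$ be the closure of $\{h_l:l\in\mathbb N\}$ in $\mathcal H$. Define
$$\mathbf h\approx\mathbf h'\iff g[\mathbf h]=[\mathbf h']\text{ for some }g\in\mathcal H.$$

**Corollary 3.3.** *Every orbit equivalence relation is Borel reducible to $\approx$.*

*Proof.* Let $G$ be a Polish group. By [BK, Theorem 2.6.1], every Borel $G$-space has a Borel equivariant embedding into the space of sequences $(A_j)_{j\ge1}$ of closed subsets of $G$, on which $G$ acts by left translation. Assign to such a sequence the nonempty closed set
$$A=(G\times\{0\})\cup\bigcup_{j\ge1}(A_j\times\{j\})\subseteq G\times\mathbb Z.$$
A translation between two sets of this form preserves the lowest level. So two sequences lie in the same $G$-orbit exactly when the associated sets are left translates of each other.

By Theorem C there are a closed subgroup $H\le\mathcal H$ and a continuous open surjective homomorphism $p:H\to G\times\mathbb Z$. Since $p$ is open, $A\mapsto p^{-1}(A)$ is Borel for the Effros Borel structures. If $g\in\mathcal H$ carries one nonempty subset of $H$ to another, then $g\in H$. Hence $p^{-1}(A)$ and $p^{-1}(A')$ are left translates in $\mathcal H$ exactly when $A$ and $A'$ are left translates. Finally, the Kuratowski–Ryll-Nardzewski theorem selects a dense sequence in $p^{-1}(A)$ in a Borel way. ∎

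## 4. Coding in a spiral

Let $\mathbb T\subseteq\mathbb C$ be the unit circle and let $\Omega=\{|z|<4\}$. On the half-strip $\Sigma=[-1,\infty)\times[-1,2]$ define
$$\sigma(x,y)=(1+2^{-x-y/4})\,e^{2\pi ix}.$$
If $\sigma(x,y)=\sigma(x',y')$, then $x-x'$ is an integer equal to $(y'-y)/4$, hence zero. So $\sigma$ embeds $\Sigma$ in $\Omega$ as a strip spiralling onto $\mathbb T$. Let $\xi$ be the continuous function on $\sigma(\Sigma)$ given by $\xi(\sigma(x,y))=x$.

Let $Z\subseteq[0,1]$ be the middle-thirds Cantor set. A *gap* is a component $I$ of $[0,1]\setminus Z$. Write $y_I$ for its midpoint and $|I|$ for its length. Fix a labelling of the gaps by pairs $(l_I,n_I)$, with $l_I\in\mathbb N$ and $n_I$ a positive integer, such that every pair occurs between any two gaps.

Given $\mathbf h\in\mathcal H^{\mathbb N}$, write $h_I=h_{l_I}$. Define the *necklace*
$$N_I=\Big\{\sigma(h_I(x),y):x\ge0,\ |y-y_I|=\tfrac{|I|}{6}\,|\sin(\pi n_Ix)|\Big\}.$$
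It is an infinite chain of simple closed curves. Its cut points are the points $\sigma(h_I(j/n_I),y_I)$ for $j\ge1$.

Let $U_1=U_1(\mathbf h)$ be the union over all $I$ of the open sets obtained by replacing the equality in this formula by $<$. Put $U_2=\Omega\setminus\overline{U_1}$ and $R_y=\sigma([0,\infty)\times\{y\})$. Then
$$K(\mathbf h):=\overline{U_1}\cap\overline{U_2}=\mathbb T\cup\bigcup_{y\in Z}R_y\cup\bigcup_IN_I.$$

**Proposition 4.1.**

1. *If $\mathbf h\approx\mathbf h'$, then some homeomorphism of $\mathbb C$, equal to the identity outside $\Omega$, carries $U_c(\mathbf h)$ onto $U_c(\mathbf h')$ for $c=1,2$.*
2. *If $K(\mathbf h)$ and $K(\mathbf h')$ are homeomorphic, then $\mathbf h\approx\mathbf h'$.*

*Proof of (1).* Suppose $g[\mathbf h]=[\mathbf h']$. Both $\{gh_l\}$ and $\{h'_l\}$ are dense in $[\mathbf h']$, and every label occurs densely in the order of gaps. By back-and-forth there is an order-preserving permutation $I\mapsto I'$ of the gaps such that $n_{I'}=n_I$, and such that $\|h'_{I'}-gh_I\|<1/m$ for the pair chosen at step $m$. Put $f_I=h'_{I'}h_I^{-1}$. By right invariance, $\|f_I-g\|\to0$ as $I$ runs through the gaps.

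Let $\phi$ be the increasing homeomorphism of $[-1,2]$ that maps each $I$ affinely onto $I'$ and is the identity outside $[0,1]$. Define $f_y\in\mathcal H$ for $y\in[-1,2]$ by

- $f_y=g$ for $y\in Z$;
- $f_y=f_I$ when $|y-y_I|\le|I|/6$;
- $f_{-1}=f_2=\mathrm{id}$;

and by linear interpolation on the remaining intervals. This is possible because $\mathcal H$ is convex. Since $f_I\to g$, the path $y\mapsto f_y$ is continuous. Its image is therefore compact, so
$$\sup_y|f_y(x)-x|\to0\qquad(x\to\infty).\tag{2}$$

The formula
$$(x,y)\mapsto\begin{cases}(f_y(x),\phi(y)),&x\ge0,\\ (x,\ (1+x)\phi(y)-xy),&-1\le x\le0\end{cases}$$
defines a continuous bijection of $\Sigma$ fixing its boundary pointwise. Transport it by $\sigma$ and extend it by the identity. The resulting bijection of $\mathbb C$ is continuous off $\mathbb T$, and it is continuous at $\mathbb T$ by (2). It has compact support, so it is a homeomorphism. Since $f_Ih_I=h'_{I'}$ and $n_I=n_{I'}$, it carries $U_1(\mathbf h)$ onto $U_1(\mathbf h')$, and hence $U_2(\mathbf h)$ onto $U_2(\mathbf h')$.

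*Proof of (2).* Let $\Theta:K(\mathbf h)\to K(\mathbf h')$ be a homeomorphism.

The components of $K(\mathbf h)\setminus\mathbb T$ are the rays $R_y$ and the necklaces. No path in $K(\mathbf h)$ reaches $\mathbb T$ from outside: along such a path $\xi$ would tend continuously to infinity, so the argument could not converge. Thus the path components of $K(\mathbf h)$ are the circle, the rays and the necklaces. These three kinds of space are not homeomorphic, so $\Theta$ preserves each kind.

The $j$-th cut point of a necklace is the only one whose removal leaves a component containing exactly $j-1$ of the cut points. So $\Theta$ also preserves the numbering of cut points.

*The circle is fixed pointwise.* Suppose $\Theta$ takes the necklace of $I$ to the necklace of $I'$. Write $n=n_I$ and $n'=n_{I'}$. Consider the cut points numbered $j+mnn'$ and let $m\to\infty$. This gives
$$\Theta(e^{2\pi ij/n})=e^{2\pi ij/n'}\qquad(j\ge1).$$
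Since $\Theta$ is injective, $n=n'$. Every $n$ occurs as a label, so $\Theta$ fixes all roots of unity and hence all of $\mathbb T$.

*The translating element.* Fix $y\in Z$. There are $y'\in Z$ and an increasing homeomorphism $g$ of $[0,\infty)$ with
$$\Theta(\sigma(x,y))=\sigma(g(x),y')\qquad(x\ge0).$$
Since $\Theta$ is uniformly continuous and fixes $\mathbb T$, we have $e^{2\pi i(g(x)-x)}\to1$. By continuity, $g(x)-x$ tends to an integer $\nu$. In particular $g$ is uniformly continuous.

Fix a term $h=h_l$ of $\mathbf h$. Choose gaps $I_n$ with label $(l,n)$ that converge to $y$. On $N_{I_n}$ consider the continuous function
$$\Delta_n(z)=\xi(\Theta z)-g(\xi(z)).$$
As $n\to\infty$, we have $|z-\sigma(\xi(z),y)|\to0$ uniformly for $z\in N_{I_n}$. Hence $|\Theta z-\sigma(g(\xi(z)),y')|\to0$ uniformly, and so $e^{2\pi i\Delta_n}\to1$ uniformly.

The points $z_n=\sigma(0,y_{I_n})\in N_{I_n}$ satisfy $\Theta z_n\to\sigma(0,y')$, so $\Delta_n(z_n)\to0$. Since necklaces are connected, it follows that $\Delta_n\to0$ uniformly.

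Let $h^{(n)}$ be the term of $\mathbf h'$ defining the necklace $\Theta(N_{I_n})$. Evaluating $\Delta_n$ at the cut points gives
$$\sup_{j\ge0}\big|h^{(n)}(j/n)-gh(j/n)\big|\to0\qquad(n\to\infty).\tag{3}$$
Fixing a large $n$ and letting $j\to\infty$ shows that $\nu=0$. Thus $g\in\mathcal H$.

The functions in (3) are increasing and $gh$ is uniformly continuous, so (3) implies $\|h^{(n)}-gh\|\to0$. Hence $gh\in[\mathbf h']$. This holds for every term $h$ of $\mathbf h$, so $g[\mathbf h]\subseteq[\mathbf h']$. The same argument for $\Theta^{-1}$ and $y'$ gives $g^{-1}[\mathbf h']\subseteq[\mathbf h]$. ∎

## 5. Disc packings

To obtain local connectedness and smoothness, we replace $U_1$ and $U_2$ by families of round discs.

A family of sets is *null* if, for each $\varepsilon>0$, only finitely many members have diameter greater than $\varepsilon$. A *packing* of a bounded open set $U\subseteq\mathbb C$ is a null family of pairwise disjoint closed Jordan discs in $U$ whose union is dense in $U$.

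Suppose a homeomorphism carries one packing onto another. If we replace it on each disc by any homeomorphism with the same image and the same boundary values, the result is still a homeomorphism, because both families are null. We use this without further comment.

We need Whyburn's theorem [W] in the following form.

> If $Q$ is a closed Jordan disc, then removing the interiors of the discs of a packing of $\operatorname{int}Q$ leaves a space homeomorphic to the Sierpiński carpet. Given packings of the interiors of two closed Jordan discs $Q$ and $Q'$, every homeomorphism $\partial Q\to\partial Q'$ extends to a homeomorphism $Q\to Q'$ carrying one packing onto the other.

Whyburn constructs the homeomorphism between the carpets. It preserves the boundary circles of the removed discs and so extends over those discs.

Fix an enumeration of $\mathbb Q+i\mathbb Q$. For a nonempty bounded open set $U$, define a packing $\mathcal D(U)=\{D_1,D_2,\dots\}$ recursively. Write
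$$Y_m=(\mathbb C\setminus U)\cup D_1\cup\dots\cup D_m\qquad(m\ge0).$$
Let $z_m$ be the first rational point outside $Y_{m-1}$, and let $D_m$ be the closed round disc with centre $z_m$ and radius
$$r_m=4^{-m}\operatorname{dist}(z_m,Y_{m-1}).$$
These discs cover all rational points of $U$, so they form a packing.

**Lemma 5.1.** *There is a continuous surjection $q:\mathbb C\to\mathbb C$ that is the identity outside $U$, maps $U$ onto $U$, and whose fibres with more than one point are exactly the discs of $\mathcal D(U)$.*

*Proof.* Let $q_m$ collapse $D_m$ to $z_m$, be the identity where $|z-z_m|\ge2r_m$, and stretch radii linearly in between. This map is 2-Lipschitz and moves points by at most $r_m$. Every point it moves has distance at least $(4^m-2)r_m\ge2^mr_m$ from $Y_{m-1}$. Thus for $n<m$ and all $z$,
$$\operatorname{dist}(q_m(z),Y_n)\ge(1-2^{-m})\operatorname{dist}(z,Y_n).\tag{4}$$

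Since $\sum_m2^mr_m<\infty$, the uniform limits
$$t_n=\lim_{m\to\infty}q_{n+1}\circ\dots\circ q_m$$
exist, and $t_n\to\mathrm{id}$ uniformly. We have $t_{n-1}=q_nt_n$. The map $t_n$ fixes $Y_n$ pointwise, and $t_n^{-1}(Y_n)=Y_n$ by (4).

Put $q=t_0$. It is surjective because it is the identity outside a bounded set. It maps $U$ onto $U$, and it collapses each $D_n$. Suppose $z\ne z'$ and $q(z)=q(z')$. There is a largest $n\ge1$ with $t_{n-1}(z)=t_{n-1}(z')$. Then $t_n(z)$ and $t_n(z')$ are distinct points identified by $q_n$, so both lie in $D_n$. Hence $z,z'\in D_n$. ∎

**Lemma 5.2.** *Let $\Phi$ be a homeomorphism of $\mathbb C$ and $U$ a nonempty bounded open set. Some homeomorphism of $\mathbb C$ agrees with $\Phi$ outside $U$ and carries $\mathcal D(U)$ onto $\mathcal D(\Phi(U))$.*

*Proof.* Let $\mathcal D'$ be the packing of $U$ obtained by applying $\Phi^{-1}$ to $\mathcal D(\Phi(U))$. Lemma 5.1 gives a map $q$ for $\mathcal D(U)$. After conjugation by $\Phi$, it also gives a map $q'$ with the same properties for $\mathcal D'$.

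Choose a translate of the dyadic grid whose lines miss the countably many points to which $q$ or $q'$ collapses a disc. Take a Whitney decomposition of $U$ in this grid. This is a locally finite cover of $U$ by closed squares $Q\subseteq U$ with disjoint interiors, satisfying $\operatorname{diam}Q\le\operatorname{dist}(Q,\mathbb C\setminus U)$.

For each $Q$, the map $q$ sends $q^{-1}(\partial Q)$ homeomorphically onto $\partial Q$, so $q^{-1}(\partial Q)$ is a Jordan curve. Since $q$ is a proper surjection with connected fibres, the preimages of the two components of $\mathbb C\setminus\partial Q$ are connected. They are therefore the inside and the outside of that curve. So $q^{-1}(Q)$ is a closed Jordan disc, and the members of $\mathcal D(U)$ meeting it form a packing of its interior. The same holds for $q'$ and $\mathcal D'$.

By Whyburn's theorem, the boundary map $(q')^{-1}q$ extends to a homeomorphism $q^{-1}(Q)\to(q')^{-1}(Q)$ matching these packings. The extensions agree on overlaps. By local finiteness they form a homeomorphism $\Xi$ of $U$ carrying $\mathcal D(U)$ onto $\mathcal D'$.

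Extend $\Xi$ by the identity. Suppose $u_n\in U$ and $u_n\to z\notin U$. Then $q(u_n)\to z$. The point $q'(\Xi u_n)$ lies in the same Whitney square as $q(u_n)$, so it also tends to $z$. Since $q'$ is proper and $(q')^{-1}(z)=\{z\}$, we get $\Xi u_n\to z$. Thus $\Xi$ is a compactly supported continuous bijection of $\mathbb C$, hence a homeomorphism. The map $\Phi\Xi$ is as required. ∎

For $c=1,2$, put $\mathcal D_c(\mathbf h)=\mathcal D(U_c(\mathbf h))$, and say that its discs have *type* $c$. Together the two families form a packing of $\Omega$. Write $z_D$ and $r_D$ for the centre and radius of a disc $D$. Let $\Lambda_c(\mathbf h)$ be the set of accumulation points of the centres of type $c$.

**Proposition 5.3.**

1. *The centre and radius of the $m$-th disc of $\mathcal D_c(\mathbf h)$ are Borel functions of $\mathbf h$.*
2. *If $\mathbf h\approx\mathbf h'$, then some homeomorphism $\Psi$ of $\mathbb C$, equal to the identity outside $\Omega$, carries $\mathcal D_c(\mathbf h)$ onto $\mathcal D_c(\mathbf h')$ for $c=1,2$.*
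3. *$K(\mathbf h)=\Lambda_1(\mathbf h)\cap\Lambda_2(\mathbf h)$.*

*Proof.* (1) The compact sets $K(\mathbf h)$ and $\overline{U_1(\mathbf h)}$ have dense sequences of points depending continuously on $\mathbf h$, so they are Borel functions of $\mathbf h$. The distance from $z$ to $\mathbb C\setminus U_1$ is $\operatorname{dist}(z,K(\mathbf h))$ if $z\in\overline{U_1}$, and is zero otherwise. Also $\mathbb C\setminus U_2=\overline{U_1}\cup(\mathbb C\setminus\Omega)$. So every step of the recursion defining the discs is Borel.

(2) Start with the homeomorphism of Proposition 4.1(1). Apply Lemma 5.2 first in $U_1$ and then in $U_2$.

(3) Clearly $\Lambda_c\subseteq\overline{U_c}$. Conversely, a point of $K(\mathbf h)$ lies in $\overline{U_c}\setminus U_c$. So each of its neighbourhoods meets infinitely many discs of type $c$. Since the family is null, the point belongs to $\Lambda_c$. ∎

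## 6. Proofs of Theorems A and B

All the relations in these theorems are Borel reducible to orbit equivalence relations. For homeomorphism of compacta, see [Z]. The others are restrictions of orbit equivalence relations of homeomorphism groups. By Corollary 3.3, it remains to reduce $\approx$ to each of them.

### Proof of Theorem A

Let $A=\{1/2<|z|<1\}$. For $c=1,2$, let $W_c$ be the union of
$$\overline A\setminus\bigcup_{D\in\mathcal D(A)}\operatorname{int}D$$
with a star consisting of $c+2$ radii of the disc $\{|z|\le1/2\}$.

Every orientation-preserving homeomorphism of $\mathbb T$ extends to a homeomorphism of the unit disc preserving $W_c$. Indeed, it is isotopic to the identity, so it extends to a homeomorphism of the plane that preserves $A$ and fixes $\{|z|\le1/2\}$ pointwise. Now apply Lemma 5.2 in $A$.

Let $P(\mathbf h)$ be obtained from $\overline\Omega$ by replacing each disc $D$ of type $c$ with $z_D+r_DW_c$. It is the decreasing intersection of the compact sets obtained by replacing only the first $m$ discs of each type. So $\mathbf h\mapsto P(\mathbf h)$ is Borel by Proposition 5.3(1).

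The half-size discs and the scaled copies of the discs of $\mathcal D(A)$ together form a packing of $\Omega$. By Whyburn's theorem, $P(\mathbf h)$ is therefore a Sierpiński carpet with a null sequence of stars attached. It is a nowhere dense plane continuum, hence one-dimensional. For each $\varepsilon>0$ it is a finite union of connected sets of diameter less than $\varepsilon$, since this holds for the carpet and for each star, and the stars form a null family. Hence it is locally connected.

Suppose $\mathbf h\approx\mathbf h'$, and take $\Psi$ from Proposition 5.3(2). It preserves orientation, because it has compact support. By the extension property of $W_c$, we can modify it inside each disc to obtain a homeomorphism of the plane that is the identity outside $\Omega$ and carries $P(\mathbf h)$ onto $P(\mathbf h')$.

Conversely, every neighbourhood of a point of the carpet contains a simple closed curve. So the centres of type $c$ are exactly the points of $P(\mathbf h)$ that are the vertex of an open neighbourhood homeomorphic to an open star with $c+2$ arms. A homeomorphism $P(\mathbf h)\to P(\mathbf h')$ thus carries the centres of type $c$ onto the centres of type $c$, and so carries $\Lambda_c(\mathbf h)$ onto $\Lambda_c(\mathbf h')$. By Proposition 5.3(3) it carries $K(\mathbf h)$ onto $K(\mathbf h')$. Proposition 4.1(2) gives $\mathbf h\approx\mathbf h'$.

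This proves the first assertion. For $n\ge2$, identify the $n$-cube with $[-5,5]^2\times[0,1]^{n-2}$ and use the sets $P(\mathbf h)\times\{0\}$. The plane homeomorphisms constructed above extend to the cube by taking the product with the identity. So this one map reduces $\approx$ to each of $\mathsf C_n$, $\mathsf H_n$ and $\mathsf R_n$. ∎

### Proof of Theorem B

Let $d=\dim M$. Let $B$ be a point if $d=2$ and the sphere $S^{d-2}$ if $d\ge3$. In both cases $B$ is connected. Working in a chart, identify $\{|z|<5\}\times B$ smoothly with an open subset of $M$.

Fix a smooth, radially symmetric function $\zeta:\mathbb C\to[0,\infty)$ that is positive exactly on the open unit disc. If $D$ is the $m$-th disc of $\mathcal D_c(\mathbf h)$, put
$$v_D(z)=(-1)^c\,\zeta\Big(\frac{z-z_D}{r_D}\Big)(z-z_D),\qquad \varepsilon_D=\frac{2^{-m}}{1+\|v_D\|_{C^m}}.$$
The series $\sum_D\varepsilon_Dv_D$ converges in $C^\infty$ to a vector field supported in $\overline\Omega$. Let $\varphi_{\mathbf h}$ be its time-one map. Let $f_{\mathbf h}\in\mathrm{Diff}^\infty(M)$ be $\varphi_{\mathbf h}\times\mathrm{id}_B$, extended by the identity. The map $\mathbf h\mapsto f_{\mathbf h}$ is Borel, by Proposition 5.3(1) and the continuous dependence of flows on vector fields.

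Write the points of $D$ as $z_D+r_D\,t\,u$, with $t\in[0,1]$ and $u\in\mathbb T$. In these coordinates $\varphi_{\mathbf h}$ is
$$(t,u)\mapsto(\kappa_D(t),u),$$
where $\kappa_D$ is an increasing homeomorphism of $[0,1]$. On $(0,1)$ we have $\kappa_D(t)<t$ for type 1 and $\kappa_D(t)>t$ for type 2. Any two interval maps of the same type are conjugate by an increasing homeomorphism: match a fundamental interval of one with a fundamental interval of the other, and extend along orbits.

Suppose $\mathbf h\approx\mathbf h'$, and take $\Psi$ from Proposition 5.3(2). For each disc $D$, let $\omega_D$ be the homeomorphism of $\mathbb T$ representing $\Psi|\partial D$, and let $\gamma_D$ conjugate $\kappa_D$ to $\kappa_{\Psi(D)}$. Replace $\Psi$ on $D$ by
$$(t,u)\mapsto(\gamma_D(t),\omega_D(u)).$$
Both time-one maps are the identity outside their discs, so the modified homeomorphism conjugates $\varphi_{\mathbf h}$ to $\varphi_{\mathbf h'}$. Its product with $\mathrm{id}_B$, extended by the identity, conjugates $f_{\mathbf h}$ to $f_{\mathbf h'}$.

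Conversely, let a homeomorphism $\Theta$ of $M$ conjugate $f_{\mathbf h}$ to $f_{\mathbf h'}$. The components of the set of points moved by $f_{\mathbf h}$ are the sets
$$O_D=(\operatorname{int}D\setminus\{z_D\})\times B.$$
So $\Theta$ induces a bijection $D\mapsto D'$ between the discs for $\mathbf h$ and the discs for $\mathbf h'$.

The boundary of $O_D$ consists of $\partial D\times B$ and the *core* $\{z_D\}\times B$. Since the discs are dense in $\Omega$, the first set lies in the closure of the union of the other components. The core is disjoint from that closure. Hence $\Theta$ maps cores onto cores. Forward orbits in $O_D$ converge to points of the core exactly when $D$ has type 1, so $D$ and $D'$ have the same type.

Let $z\in K(\mathbf h)$ and $c\in\{1,2\}$. Choose distinct discs $D_j$ of type $c$ with $z_{D_j}\to z$. For every $b\in B$, the point
$$\Theta(z,b)=\lim_j\Theta(z_{D_j},b)$$
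lies in $\overline\Omega\times B$ and has first coordinate $\theta(z)=\lim_jz_{D'_j}$. This coordinate does not depend on $b$, and it belongs to $\Lambda_c(\mathbf h')$. As this holds for both values of $c$, we have $\theta(z)\in K(\mathbf h')$.

The map $\theta:K(\mathbf h)\to K(\mathbf h')$ is continuous, and the same construction for $\Theta^{-1}$ gives its inverse. By Proposition 4.1(2), $\mathbf h\approx\mathbf h'$.

Thus $\mathbf h\mapsto f_{\mathbf h}$ reduces $\approx$ to topological conjugacy, both in $\mathrm{Diff}^\infty(M)$ and in $\mathrm{Homeo}(M)$. ∎

## References

- [BC] H.-J. Bandelt and V. Chepoi, *Metric graph theory and geometry: a survey*, Contemp. Math. 453 (2008), 49–86.
- [BK] H. Becker and A. S. Kechris, *The Descriptive Set Theory of Polish Group Actions*, Cambridge University Press, 1996.
- [CG1] C. Chang and S. Gao, *The complexity of the classification problem of continua*, Proc. Amer. Math. Soc. 145 (2017), 1329–1342.
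- [CG2] C. Chang and S. Gao, *The complexity of the classification problems of finite-dimensional continua*, arXiv:1904.09634.
- [Ch] V. Chepoi, *Graphs of some CAT(0) complexes*, Adv. in Appl. Math. 24 (2000), 125–179.
- [Ci] T. Cieśla, *Completeness of the homeomorphism relation of locally connected continua*, arXiv:1712.02570.
- [D] L. Ding, *On surjectively universal Polish groups*, Adv. Math. 231 (2012).
- [DLP] L. Ding, R. Li and B. Peng, *Complete orbit equivalence relation and non-universal Polish groups*, arXiv:2601.13030.
- [DV] J. Dudák and B. Vejnar, *The complexity of homeomorphism relations on some classes of compacta with bounded topological dimension*, Fund. Math. 263 (2023), 1–22.
- [FG] M. Foreman and A. Gorodetski, *Anti-classification results for smooth dynamical systems*, arXiv:2206.09322.
- [G] S. Gao, *Invariant Descriptive Set Theory*, CRC Press, 2009.
- [GP] S. Gao and V. Pestov, *On a universality property of some abelian Polish groups*, Fund. Math. 179 (2003), 1–15.
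- [H] G. Hjorth, *Classification and Orbit Equivalence Relations*, American Mathematical Society, 2000.
- [K] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
- [KV] P. Krupski and B. Vejnar, *The complexity of homeomorphism relations on some classes of compacta*, arXiv:1808.08760.
- [Pe] V. Pestov, *Forty-plus annotated questions about large topological groups*, in *Open Problems in Topology II*, Elsevier, 2007.
- [Pg] B. Peng, *Anti-classification results for conjugacy of diffeomorphisms on manifolds*, arXiv:2505.09491.
- [Sa] M. Sageev, *Ends of group pairs and non-positively curved cube complexes*, Proc. London Math. Soc. 71 (1995), 585–617.
- [V] M. van de Vel, *Theory of Convex Structures*, North-Holland, 1993.
- [W] G. T. Whyburn, *Topological characterization of the Sierpiński curve*, Fund. Math. 45 (1958), 320–324.
- [Z] J. Zielinski, *The complexity of the homeomorphism relation between compact metric spaces*, Adv. Math. 291 (2016), 635–645.
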